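# Zero-cycles, the Brauer–Manin obstruction and the finiteness of Brauer groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective variety of dimension $d\ge2$ over a finite field of characteristic $p$, and let $\ell\ne p$. We prove that every class in $H^{2d-2}(X,\mathbb Z_\ell(d-1))$ comes from a smooth surface. Hence the Tate conjecture for surfaces is equivalent to the strong integral Tate conjecture for one-cycles. It follows that over global function fields, finiteness of Tate–Shafarevich groups implies the local–global conjecture for zero-cycles, away from $p$, for every smooth projective variety. Over $\mathbb Q$, we show that finiteness of Tate–Shafarevich groups implies this conjecture for almost all products of elliptic curves.

## 1. Introduction

Skorobogatov and Zarhin [SZ] study the finiteness of Brauer groups and the Brauer–Manin set of a product. Behind such computations lies the question of whether the Brauer–Manin obstruction is the only one. For zero-cycles, Colliot-Thélène, Sansuc, Kato and Saito conjectured that it always is (see [CT], [Wi]).

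Fix a prime $\ell$ and put $\widehat A=\varprojlim A/\ell^nA$. Let $V$ be a smooth projective geometrically connected variety over a global field $K$ of characteristic different from $\ell$. The $\ell$-primary part of the conjecture says that the complex
$$\widehat{CH_0(V)}\longrightarrow\prod_v\widehat{CH_0(V_{K_v})}\longrightarrow \operatorname{Hom}(\operatorname{Br}(V)\{\ell\},\mathbb Q/\mathbb Z)\tag{E$_\ell$}$$
is exact. At archimedean places the Chow group is taken modulo norms from $\mathbb C$.

In characteristic $p\neq\ell$ we use the following standard hypothesis.

**(T)** *The group $\operatorname{Br}(S)\{\ell\}$ is finite for every smooth projective surface $S$ over a finite field of characteristic $p$.*

This is independent of $\ell$. It is equivalent to the Tate conjecture for divisors on these surfaces, and to the finiteness of the $\ell$-primary Tate–Shafarevich groups of all Jacobians over global fields of characteristic $p$ [Ta], [Gr].

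### Previous results

* Saito [Sa] proved (E$_\ell$) for curves whose Jacobian has finite Tate–Shafarevich group.
* Assuming (T), Schoen [Sch] proved the integral Tate conjecture for one-cycles over $\overline{\mathbb F}_p$. Applications to (E$_\ell$) need the stronger statement over the finite field itself.
* That statement is known for special classes: certain conic bundles [PS], certain products of a curve and a surface [CTSc], and fibrations in rational surfaces [Ti]. See also [RC] for rationally connected varieties.
* The best general result is due to Scavia and Suzuki [ScS]. Assuming (T), they prove it when $p>2$ and the variety lifts to the Witt vectors, for all but finitely many $\ell$. They can trade the lifting hypothesis for a stronger form of the Tate conjecture. A statement for almost all $\ell$ does not address zero-cycles of degree one, where only the primes dividing the index matter.
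* Over number fields, there is partial evidence for products of elliptic curves [Ga], [Wil]. There is also a conditional result on zero-cycles of degree one on surfaces $y^2=f_1(x_1)f_2(x_2)$ [CTSS].

### New results

The first theorem is unconditional.

**Theorem A.** *Let $X$ be a smooth projective variety of dimension $d\ge 2$ over a finite field $\mathbb F$ of characteristic $p\ne\ell$. Every $\alpha\in H^{2d-2}(X,\mathbb Z_\ell(d-1))$ has the form $f_*\beta$, where $f:S\to X$ is a morphism from a smooth projective surface over $\mathbb F$ and $\beta\in H^2(S,\mathbb Z_\ell(1))$.*

The surface need not be geometrically connected. The cases $p=2$ and $\ell=2$ are included.

**Theorem B.** *Hypothesis (T) holds if and only if*
$$CH_1(X)\otimes\mathbb Z_\ell\longrightarrow H^{2d-2}(X,\mathbb Z_\ell(d-1))$$
*is surjective for every smooth projective variety $X$, of any dimension $d$, over every finite field of characteristic $p$.*

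**Theorem C.** *Assume (T). Then (E$_\ell$) is exact for every smooth projective geometrically connected variety $V$ over a global field of characteristic $p$, and every $\ell\neq p$. In particular, if $V$ has a family of local zero-cycles of degree one orthogonal to $\operatorname{Br}(V)$, then $V$ has a zero-cycle whose degree is a power of $p$.*

No regular model of $V$ is assumed. Here are two consequences of (T).

1. An everywhere locally soluble smooth hypersurface of dimension at least $3$ and degree prime to $p$ has a zero-cycle of degree one. Indeed, its Brauer group is constant away from $p$.
2. For every smooth projective threefold $X$ over a finite field, $H^3_{\rm nr}(X,\mathbb Q_\ell/\mathbb Z_\ell(2))$ is divisible, by Theorem B and [CTK, Théorème 2.2]. For geometrically uniruled $X$ this group has finite exponent [CTK, §3], so it vanishes. This is the $\ell$-primary part of [CTK, Conjecture 5.7].

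Over number fields we return to products.

**Theorem D.** *Let $E_1,\dots,E_r$ be elliptic curves over a number field $k$ with a real place. Assume that their Tate–Shafarevich groups over all finite extensions of $k$ are finite. If the Galois image in $\prod_i\operatorname{Aut}E_i[\ell]$ contains $\mathrm{SL}_2(\mathbb F_\ell)^r$, then (E$_\ell$) is exact for $E_1\times\dots\times E_r$.*

Over $\mathbb Q$, the Galois hypothesis holds at all primes simultaneously for a set of $r$-tuples of density one. For $\ell\ge5$ this follows from Jones's theorem on pairs [Jo], since $\mathrm{SL}_2(\mathbb F_\ell)$ is perfect. For $\ell=2,3$ it follows from Hilbert irreducibility.

We do not treat the $p$-primary part in characteristic $p$, or general varieties over number fields.

### Method

Following Schoen, we use Chebotarev's theorem to find a surface in a threefold on which a sign forces a new Tate class. To control that class integrally, we study the action of monodromy on the affine space of all lifts of $\alpha$ to a surface. We show that it is transitive on the unimodular lifts of given self-intersection.

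The algebra (§2) is an $\ell$-adic version of the theory of vanishing lattices of Ebeling and Janssen [Eb], [Be]. The geometry (§3) transplants vanishing cycles from quartic surfaces into an arbitrary threefold, so that only the quartics need to be lifted to characteristic zero. Theorems A and B are proved in §4, and Theorem C in §5. The proof of Theorem D in §6 is independent of the rest.

## 2. Reflection groups over $\mathbb Z_\ell$

Let $N$ be a finitely generated $\mathbb Z_\ell$-module with a symmetric bilinear form $N\times N\to\mathbb Z_\ell$. Torsion and degeneracy are allowed.

A *root* is an element $\delta$ with $\delta^2=-2$. Its reflection is $s_\delta(x)=x+(x\cdot\delta)\delta$. For a submodule $M$, we call $x$ *$M$-unimodular* if $x\cdot M=\mathbb Z_\ell$. A *hyperbolic plane* $\langle e,f\rangle$ has $e^2=f^2=0$ and $e\cdot f=1$.

If $e^2=e\cdot a=0$ and $a^2\in2\mathbb Z_\ell$, the Eichler transvection
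$$\tau(e,a)(x)=x+(x\cdot e)a-\big(x\cdot a+\tfrac12a^2(x\cdot e)\big)e$$
is an isometry. Direct calculation gives
$$\tau(e,a)\tau(e,b)=\tau(e,a+b),\qquad s_{\delta+e}s_\delta=\tau(e,\delta)\quad\text{for a root }\delta\perp e.\tag{2.1}$$

The next lemma is a form of Eichler's criterion.

**Lemma 2.1.** *Let $U=\langle e,f\rangle\subset N$ be a hyperbolic plane. Let $M_1\subset U^\perp$ be an even submodule containing a hyperbolic plane $\langle e',f'\rangle$, and put $M_0=U\oplus M_1$. If $x,y\in N$ are $M_0$-unimodular, $x-y\in M_0$ and $x^2=y^2$, then $x$ and $y$ are conjugate under the group generated by the $\tau(e,a)$ and $\tau(f,a)$ with $a\in M_1$.*

*Proof.* This group preserves every coset of $M_0$. We first move $x$ so that $x\cdot e=1$.

If neither $x\cdot e$ nor $x\cdot f$ is a unit, choose $a\in M_1$ with $x\cdot a$ a unit. Applying $\tau(f,a)$ makes $x\cdot e$ a unit. Next, if $x\cdot e'$ is not a unit, one of $\tau(e,f')$ and $\tau(f,f')$ makes it a unit. Finally, $\tau(f,ce')$ replaces $x\cdot e$ by $x\cdot e-c(x\cdot e')$, which equals $1$ for suitable $c$.

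Do the same for $y$, and let $a$ be the $M_1$-component of $y-x$. Then $\tau(e,a)x=y+ce$ for some $c$. Comparing squares gives $c=0$. ∎

Let $a_1,\dots,a_8$ be simple roots of the negative definite lattice $E_8$. The ten roots
$$a_1,\ \dots,\ a_8,\quad a_1+e,\quad e-f\tag{2.2}$$
form a basis of the unimodular lattice $E_8\oplus U$.

**Proposition 2.2.** *Let $\Delta\subset N$ be a set of roots, $M$ its span, and $G$ the closed group generated by its reflections. Assume that:*

1. *$\Delta$ is $G$-stable, and $G$ is transitive on $\Delta$ modulo the radical of $N$;*
2. *$\Delta$ contains ten elements with the Gram matrix of (2.2).*

*Then any two $M$-unimodular elements $x,y\in N$ with $x-y\in M$ and $x^2=y^2$ are conjugate under $G$. In particular, $\Delta$ contains every $M$-unimodular root of $M$.*

*Proof.* The module $M$ is even. The ten elements span a copy of $(E_8\oplus U)\otimes\mathbb Z_\ell$, and we name them as in (2.2). Put
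$$M_1=\{a\in M\cap U^\perp:\ \tau(e,a)\in G\},\qquad M_0=U\oplus M_1.$$
By (2.1), $M_1$ is a closed subgroup, hence a submodule, and it contains $a_1$. It is stable under the $s_{a_i}$, so it contains $E_8\otimes\mathbb Z_\ell$. By Chevalley–Warning and Hensel's lemma it therefore contains a hyperbolic plane $U'=\langle e',f'\rangle$. The reflection $s_{e-f}$ exchanges $e$ and $f$, so $\tau(f,a)\in G$ for $a\in M_1$. By Lemma 2.1 it suffices to prove that $M_0=M$.

Suppose that $\delta\in\Delta$ is $M_0$-unimodular. Let $w$ be its component orthogonal to $U\oplus U'$, and choose $c$ so that $y=w+f'+ce'$ is a root. Lemma 2.1 shows that both $y$ and $y+e$ lie in $G\delta\subset\Delta$. By (2.1), $y\in M_1$. Hence $\delta\in M_0$.

Thus each $\delta\in\Delta$ satisfies $\delta\in M_0$ or $\delta\cdot M_0\subset\ell\mathbb Z_\ell$. In both cases $s_\delta$ preserves $M_0+\ell M$. So $M_0$-unimodularity is a $G$-invariant property. It depends only on the class modulo the radical, and it holds for $a_1$. By (1) it holds for all of $\Delta$. Therefore $\Delta\subset M_0$. ∎

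## 3. Vanishing cycles in characteristic $p$

We write $B_{(z)}$ for the strict localisation of a scheme $B$ at a geometric point $z$. A *node* is an ordinary double point of a surface.

### 3.1. The class attached to a node

Let $B$ be a noetherian strictly henselian local scheme with algebraically closed residue field, on which $\ell$ is invertible. Let $Y\to B$ be flat, separated, of finite type and of relative dimension $2$. Suppose that the closed fibre has a node. Étale locally at the node, $Y$ has an equation
$$xy+u^2+\beta u+\gamma=0,\tag{3.1}$$
with $\beta,\gamma$ in the maximal ideal [SGA7, XV, 1.3]. The node persists over the locus $\beta^2=4\gamma$.

Let $B'\to B$ be the double cover on which $u^2+\beta u+\gamma=(u-r)(u-r')$. It is again strictly henselian. Blowing up $(x,u-r)$ gives Atiyah's small resolution. This changes $Y_{B'}$ only along a subscheme finite over $B'$, so it defines a proper morphism of algebraic spaces $\widetilde Y\to Y_{B'}$. The map $g:\widetilde Y\to B'$ is flat, and it is smooth near the exceptional locus. That locus is a $\mathbb P^1$-bundle over $\{r=r'\}$.

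The class of the exceptional curve in the closed fibre extends uniquely to a section $\epsilon$ of $R^2g_!\mathbb Z_\ell(1)$. At every point of $\{r=r'\}$ it is the class of the exceptional curve. At a geometric point $b$ of $B'$ with $r\neq r'$ it gives a class
$$\epsilon_b\in H^2_c(Y_b,\mathbb Z_\ell(1)).$$
These classes are compatible with specialisation. So are cup products and traces, which gives two properties.

**(N1)** We have $\epsilon_b^2=-2$.

**(N2)** Suppose that the node persists at $z$, and that $b\to B$ factors through $B_{(z)}$. Then $\epsilon_b$ pairs to zero with every class coming from $H^2(Y\times_BB_{(z)},\mathbb Z/\ell^n(1))$.

For (N2), compute the pairing in the fibre over $z$, where the exceptional curve maps to a point of $Y$.

### 3.2. Hypersurface sections

Let $X$ be a smooth connected projective threefold over $\overline{\mathbb F}$. Let $\mathcal L$ be the fourth power of a very ample line bundle. Put $\mathbb P=|\mathcal L|$, write $S_z$ for the surface corresponding to $z$, and let $\mathbb P^\circ$ be the locus of smooth surfaces. Its complement $D$ is an irreducible hypersurface. A general member of $D$ is *one-nodal*: it has exactly one singular point, which is a node.

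Let $\eta$ be a geometric generic point of $\mathbb P$, and put $H=H^2(S_\eta,\mathbb Z_\ell(1))$. We use the following facts from Picard–Lefschetz theory [SGA7, XV, XVII, XVIII], [De, §4].

**(V1)** Let $S_z$ be one-nodal, and choose $\eta\to\mathbb P_{(z)}$. For $\Lambda=\mathbb Z_\ell$ or $\mathbb Z/\ell^n$, the cone of $R\Gamma(S_z,\Lambda)\to R\Gamma(S_\eta,\Lambda)$ is $\Lambda[-2]$. The image of $H^2(S_z,\mathbb Z_\ell(1))$ in $H$ is the orthogonal complement of a vector $\nu\in H\otimes\mathbb Q_\ell$ with $\nu^2=-2$. The vectors $\pm\nu$ obtained in this way are the *vanishing cycles*.

**(V2)** The vanishing cycles are conjugate up to sign under $\pi_1(\mathbb P^\circ)$. Each is the image of an element of the kernel of the Gysin map $H\to H^4(X,\mathbb Z_\ell(2))$.

Indeed, $\nu^\perp$ is unchanged when $z$ is generised to the generic point of $D$, and all specialisations to that point are Galois conjugate. By (N1) and (N2), $\epsilon_\eta$ maps to $\pm\nu$. By (N2) and Poincaré duality, the Gysin map kills $\epsilon_\eta$.

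**(V3)** In a Lefschetz pencil, the inertia group at a singular fibre acts on $H\otimes\mathbb Q_\ell$ through $\{1,s_\nu\}$, by the quadratic character of $B'/B$. This character is nontrivial, also for $p=2$: the total space is smooth, so $\gamma$ in (3.1) is a uniformiser.

**Proposition 3.1.** *There are ten vanishing cycles with the Gram matrix of (2.2).*

*Proof.* **Step 1: quartic surfaces.** Suppose that $X=\mathbb P^3$ and $\mathcal L=\mathcal O(4)$. Let $W=W(\overline{\mathbb F})$, and embed $W$ in $\mathbb C$. Lift a Lefschetz pencil of quartics to $W$, choosing a lift that is general over $\mathbb C$. Let $\mathcal H$ be the local system of groups $H^2(\,\cdot\,,\mathbb Z_\ell(1))$ on the locus of smooth fibres in $\mathbb P^1_W$. Let $C$ be the normalisation of $\mathbb P^1_W$ in the double cover defined by $\det\mathcal H$.

Let $B$ be the strict localisation of $\mathbb P^1_W$ at a closed point with singular fibre. In (3.1), $\gamma$ is a uniformiser modulo $p$. Hence $B'$ is formally smooth over $W$, with parameter $r$. By §3.1 the family has a smooth proper model over $B'$, so $\mathcal H$ becomes constant there. By (V3), $\det\mathcal H$ is not constant over $B$. Therefore $C\times_{\mathbb P^1_W}B=B'$.

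It follows that $C$ is smooth and proper over $W$, with connected geometric fibres, and that $\mathcal H$ extends to a local system on $C$. We have $\pi_1(C_{\overline{\mathbb F}})=\pi_1(C)$. So the monodromy group in characteristic $p$ contains all elements of determinant $1$ of the complex monodromy group.

The primitive cohomology lattice of a complex quartic is
$$L=U^{2}\oplus E_8^{2}\oplus\langle-4\rangle .$$
The complex monodromy group consists of all isometries of $H^2$ that fix the hyperplane class and have trivial real spinor norm [Be]. In particular it contains all Eichler transvections of $L$. By continuity, the monodromy group in characteristic $p$ contains $\tau(e,a)$ and $\tau(f,a)$ for all $a\in L\otimes\mathbb Z_\ell$ orthogonal to the first copy of $U$.

Every root of $L\otimes\mathbb Z_\ell$ is unimodular. For odd $\ell$ its square is a unit. For $\ell=2$ its square is not divisible by $4$, so its component in $U^2\oplus E_8^2$ is not divisible by $2$. By Lemma 2.1 the roots form one monodromy orbit. One of them is a vanishing cycle, so all of them are. This proves the proposition for quartics.

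**Step 2: an arbitrary threefold.** We rescale coordinates near a point $P\in X$. Choose an affine neighbourhood $X^\circ$ on which $\mathcal L$ is trivial, and an étale map $x:X^\circ\to\mathbb A^3$ with $x^{-1}(0)=\{P\}$.

The map $H^0(X,\mathcal L)\to\mathcal O_P/\mathfrak m_P^5$ is surjective. Let $J$ be its kernel, and choose sections $s_I$ lifting the monomials $x^I$ with $|I|\le4$. Let $B$ be the smooth variety of triples $(t,a,h)$, where $t\in\mathbb A^1$, $a=(a_I)\neq0$ and $h\in J$. Put
$$F=\sum_I t^{4-|I|}a_Is_I+h .$$

On the smooth $B$-scheme
$$\{(b,\xi,q)\in B\times\mathbb A^3\times X^\circ:\ x(q)=t\xi\}$$
the function $F/t^4$ is regular. Its zero scheme $Y$ is flat over $B$, and its fibres are as follows.

* Over $t\ne0$ they are the surfaces $\{F=0\}\cap X^\circ$. The corresponding map $\{t\neq0\}\to\mathbb P$ is smooth.
* Over $B_0=\{t=0\}$ they are the affine quartics $\sum a_I\xi^I=0$.

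Let $\eta_0$ and $\eta$ be geometric generic points of $B_0$ and $B$, and fix $\eta\to B_{(\eta_0)}$. Let $Q$ be the projective quartic at $\eta_0$. Extension by zero and specialisation give maps, with coefficients $\mathbb Z_\ell(1)$,
$$H^2(Q)\longleftarrow H^2_c(Y_{\eta_0})\longrightarrow H^2_c(Y_\eta)\longrightarrow H^2(S_\eta).\tag{3.2}$$
All three preserve intersection numbers. By Step 1, it suffices to lift each vanishing cycle $\nu$ of $Q$ to a class in $H^2_c(Y_{\eta_0})$ whose image on the right is a vanishing cycle.

Fix a closed point $z\in B_0$ whose projective quartic is one-nodal, with its node in $\mathbb A^3$. By (V2), $\nu$ is attached to some map $\eta_0\to (B_0)_{(z)}$. This gives maps $\eta\to B_{(\eta_0)}\to B_{(z)}$.

Apply §3.1 to $Y$ over $B_{(z)}$. Since $Y_{\eta_0}$ is smooth, the double cover is étale at $\eta_0$, and we may lift $B_{(\eta_0)}$ to it. We obtain a class $\epsilon_{\eta_0}$ which maps to $\epsilon_\eta$ in (3.2). By (N1) and (N2), its image in $H^2(Q)$ is $\pm\nu$.

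Let $z'$ be a geometric generic point of a component of the divisor $\beta^2=4\gamma$ in $B_{(z)}$. This divisor is nonempty and does not contain $\eta_0$. So $z'$ has codimension one, $t\ne0$ at $z'$, and $S_{z'}$ is singular. Hence $z'$ maps to the generic point of $D$, and $S_{z'}$ is one-nodal. Since $\eta$ is generic, the map $\eta\to B_{(z)}$ lifts to $B_{(z')}$. By (N1) and (N2), the image of $\epsilon_\eta$ in $H^2(S_\eta)$ has square $-2$ and is orthogonal to $H^2(S_{z'})$. It is therefore a vanishing cycle. ∎

## 4. Proofs of Theorems A and B

We may assume that $X$ is geometrically connected. The case $d=2$ of Theorem A is trivial.

If $d\ge4$, choose a smooth ample divisor $X'\subset X$ over $\mathbb F$ [Po]. Its affine complement has $\ell$-cohomological dimension at most $d+1<2d-2$. So $\alpha$ comes from $X'$. We may thus assume that $d=3$ and $\alpha\in H^4(X,\mathbb Z_\ell(2))$.

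### 4.1. The module of lifts of $\alpha$

Take $\mathcal L$ and $\mathbb P$ as in §3.2, but over $\mathbb F$. Let $\pi:\mathcal S\to\mathbb P$ be the universal surface. Let $\mathcal C\in D^b_c(\mathbb P,\mathbb Z_\ell)$ be the pullback from $\operatorname{Spec}\mathbb F$ of $R\Gamma(\overline X,\mathbb Z_\ell(2))[4]$. The class $\alpha$ defines a morphism $\mathbb Z_\ell\to\mathcal C$. Choose a distinguished triangle
$$\mathcal K\longrightarrow R\pi_*\mathbb Z_\ell(1)[2]\oplus\mathbb Z_\ell\xrightarrow{(\mathrm{Gysin},\,-\alpha)}\mathcal C\longrightarrow\mathcal K[1],\tag{4.1}$$
and put $\mathcal N=\mathcal H^0(\mathcal K)$. At every geometric point $z$ there is an exact sequence
$$H^3(\overline X,\mathbb Z_\ell(2))\to\mathcal N_z\xrightarrow{(c,\kappa)}H^2(S_z,\mathbb Z_\ell(1))\oplus\mathbb Z_\ell\to H^4(\overline X,\mathbb Z_\ell(2)).\tag{4.2}$$

The sheaf $\mathcal N$ is lisse on $\mathbb P^\circ$. Put $N=\mathcal N_\eta$, with the form $x\cdot y=c(x)\cdot c(y)$. The group $\Pi=\pi_1(\mathbb P^\circ,\eta)$ acts on $N$, preserving this form and $\kappa$. Let $G$ be the image of the geometric fundamental group in $\operatorname{Aut}N$.

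By weak Lefschetz, $\kappa$ is surjective. The Gysin triangle gives an isomorphism of $\Pi$-modules
$$M:=\ker\kappa\cong H^3(X_\eta\setminus S_\eta,\mathbb Z_\ell(2)).$$
Let $\Delta$ be the set of $\delta\in M$ such that $c(\delta)\in H\otimes\mathbb Q_\ell$ is a vanishing cycle and $s_\delta\in G$.

**Lemma 4.1.** *The reflections in $\Delta$ generate $G$ topologically, $\Delta$ spans $M$, and the hypotheses of Proposition 2.2 hold.*

*Proof.* Use the geometric generic line $\mathbb P^1\to\mathbb P$, which is a Lefschetz pencil. By Bertini's irreducibility theorem its monodromy group is $G$. Since $\mathbb P^1$ is simply connected, $G$ is topologically generated by inertia groups. By (V3), each of these is generated by its elements $\sigma$ that act on $H\otimes\mathbb Q_\ell$ as the reflection $s_\nu$.

Fix such a $\sigma$, at a point $z$. Suppose that $x\in N$ and $c(x)\cdot\nu=0$. By (V1), $c(x)$ comes from $S_z$. The outer terms of (4.2) are geometrically constant, so $x$ comes from $\mathcal N_z$. Hence $\sigma x=x$.

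By Proposition 3.1 and (V2), some vanishing cycle pairs to $1$ with $\nu$, and it lifts to an element $x_0\in M$. Put $\delta=\sigma x_0-x_0\in M$. Then $c(\delta)=\nu$ in $H\otimes\mathbb Q_\ell$. Applying the previous paragraph to $x-(x\cdot\delta)x_0$ gives $\sigma=s_\delta$ on all of $N$. This proves the first assertion.

The set $\Delta$ is $G$-stable and nonempty. By (V2) it maps onto the set of vanishing cycles, which is a single orbit because $s_\nu\nu=-\nu$. Together with Proposition 3.1, this gives hypotheses (1) and (2).

It remains to show that $\Delta$ spans $M$. The group $G$ acts trivially on the quotient of $M$ by this span. By Nakayama's lemma it is enough to prove that $(M/\ell)_G=0$.

Let $\rho:\mathcal W\to\mathbb P^1$ be the family of complements $X\setminus S_t$ in the pencil, and put $\mathcal F=R^3\rho_!\mathbb F_\ell$. The fibres are smooth affine threefolds. So $R^i\rho_!\mathbb F_\ell=0$ for $i<3$, and $\mathcal F_\eta$ is dual to $M/\ell$.

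At a singular fibre $z$, (V1) gives an exact sequence $0\to\mathcal F_z\to\mathcal F_\eta\to\mathbb F_\ell$. Inertia acts nontrivially on $M/\ell$, since $x_0\cdot\delta=1$ shows that $\delta\notin\ell M$. So $\mathcal F_z$ is exactly the space of inertia invariants in $\mathcal F_\eta$. Consequently
$$\mathcal F_\eta^G=H^0(\mathbb P^1,\mathcal F)=H^3_c(\mathcal W,\mathbb F_\ell).$$
Let $A$ be the base curve of the pencil. Then $\mathcal W\to X\setminus A$ is an $\mathbb A^1$-bundle, so the last group is $H^1_c(X\setminus A,\mathbb F_\ell)$. This vanishes, because $A$ is connected and $H^1(X,\mathbb F_\ell)\to H^1(A,\mathbb F_\ell)$ is injective. ∎

### 4.2. An open set of elements with a fixed lift

**Lemma 4.2.** *There is $\phi\in\Pi$, lying over the Frobenius of $\mathbb F$, such that every $\phi'\in\Pi$ sufficiently close to $\phi$ fixes some $x'\in N$ with $\kappa(x')\in\mathbb Z_\ell^\times$.*

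*Proof.* By hard Lefschetz [De], there is an orthogonal decomposition
$$H\otimes\mathbb Q_\ell=H^2(\overline X,\mathbb Q_\ell(1))\oplus H_{\rm van},$$
where $H_{\rm van}$ is the kernel of the Gysin map. Projection to $H_{\rm van}$, together with $\kappa$, gives an exact sequence of $\Pi$-modules
$$0\to R\to N\otimes\mathbb Q_\ell\to H_{\rm van}\oplus\mathbb Q_\ell\to0.\tag{4.3}$$
Here $R$ is a quotient of $H^3(\overline X,\mathbb Q_\ell(2))$, and $M$ maps onto a lattice in $H_{\rm van}$.

Name ten elements of $\Delta$ as in (2.2). Choose $x\in N$ with $\kappa(x)=1$ and $x\cdot e=1$. After adding a multiple of $e$, we may assume that its image $v\in H_{\rm van}$ has $v^2\ne0$.

Take any $\phi$ over Frobenius. The elements $x$ and $\phi x$ are $M$-unimodular, are congruent modulo $M$, and have the same square. By Proposition 2.2 we can change $\phi$ by a geometric element so that $\phi x=x$.

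Let $H'=v^\perp\subset H_{\rm van}$. By Proposition 2.2, the stabiliser $G_x$ contains the reflection in every $M$-unimodular root of $M$ orthogonal to $x$. One such root is $a_1-(a_1\cdot x)e$. The images of these roots thus form a nonempty $\ell$-adically open subset of the quadric $\{w\in H':w^2=-2\}$. This quadric is smooth and geometrically irreducible, so the subset is Zariski dense. Reflections generate the orthogonal group, so the image of $G_x$ is Zariski dense in $\mathrm O(H')$.

The condition $\det(1-g)\neq0$ defines a Zariski open subset of $\mathrm O(H')$, which contains $-1$. Changing $\phi$ by an element of $G_x$, we may therefore assume that $1-\phi$ is invertible on $H'$. It is also invertible on $R$, by the Weil conjectures. Hence the fixed space of $\phi$ on $N\otimes\mathbb Q_\ell$ has dimension $2$.

Every isometry $g$ of a nondegenerate quadratic space satisfies
$$\det(1-g)=\det(-g)\det(1-g).$$
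It follows that $\det(-\phi\mid H')=1$, so $\det(-\phi\mid H_{\rm van})=-1$. This sign is locally constant on $\Pi$. By the same identity, every $\phi'$ near $\phi$ has a nonzero fixed vector in $H_{\rm van}$.

For such $\phi'$, the map $1-\phi'$ is still invertible on $R$. By (4.3), the fixed space of $\phi'$ on $N\otimes\mathbb Q_\ell$ has dimension at least $2$. By semicontinuity of rank, the dimension is exactly $2$. So the fixed space varies continuously with $\phi'$.

We can therefore choose $x'\in N$, tending to $x$ as $\phi'\to\phi$, whose image in $N\otimes\mathbb Q_\ell$ is fixed by $\phi'$. The element $\phi'x'-x'$ lies in the finite group $N_{\rm tors}$ and tends to $0$. So it is $0$ for $\phi'$ near $\phi$. Finally, $\kappa(x')$ tends to $1$. ∎

### 4.3. Conclusion

By Chebotarev's theorem there is a closed point $t\in\mathbb P^\circ$ with a Frobenius element as close to $\phi$ as we wish. We may thus assume that $[\mathbb F(t):\mathbb F]\equiv1\pmod\ell$, and that there is $x'\in H^0(t,\mathcal N)$ with $u=\kappa(x')$ a unit.

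The field $\mathbb F(t)$ has cohomological dimension one, so $x'$ lifts to $H^0(t,\mathcal K)$. Let $S$ be the fibre of $\pi$ over $t$, a smooth surface over $\mathbb F(t)$. The triangle (4.1) gives $\beta\in H^2(S,\mathbb Z_\ell(1))$ whose Gysin image in $H^4(X_{\mathbb F(t)},\mathbb Z_\ell(2))$ is $u\alpha_{\mathbb F(t)}$. Its direct image on $X$ is $u[\mathbb F(t):\mathbb F]\alpha$, which is a unit multiple of $\alpha$. This proves Theorem A. ∎

For a surface $S$, the Kummer sequence identifies the cokernel of $\operatorname{Pic}(S)\otimes\mathbb Z_\ell\to H^2(S,\mathbb Z_\ell(1))$ with $T_\ell\operatorname{Br}(S)$. This vanishes exactly when $\operatorname{Br}(S)\{\ell\}$ is finite. Theorem B now follows from Theorem A, the case $d\le1$ being trivial. ∎

## 5. Proof of Theorem C

Let $K=\mathbb F(C)$ with $C$ a smooth projective curve, and let $n=\dim V\geq1$. Let $(z_v)$ lie in the kernel of the second map of (E$_\ell$).

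**Step 1: varieties with a good model.** Suppose that $V$ is the generic fibre of a flat projective morphism $\mathcal X\to C$, with $\mathcal X$ regular and every reduced closed fibre a simple normal crossings divisor. We combine the duality argument of Saito [Sa] and Colliot-Thélène [CT, §3] with a theorem of Saito and Sato [SS]. Put $\Lambda=\mathbb Z/\ell^m$. Their theorem says that, for such a model, the cycle map
$$CH_1(\mathcal X_{\mathcal O_v})/\ell^m\longrightarrow H^{2n}(\mathcal X_{\mathcal O_v},\Lambda(n))\tag{5.1}$$
is bijective.

Lift each $z_v$ to $Z_v\in\widehat{CH_1(\mathcal X_{\mathcal O_v})}$. Let $\Sigma$ be a finite set of places, and let $\mathcal X^\Sigma$ be the complement of the fibres over $\Sigma$. Localisation and proper base change give an exact sequence
$$H^{2n}(\mathcal X,\Lambda(n))\to\bigoplus_{v\in\Sigma}H^{2n}(\mathcal X_{\mathcal O_v},\Lambda(n))\xrightarrow{\partial}H^{2n+1}_c(\mathcal X^\Sigma,\Lambda(n)).$$
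By Poincaré duality over $\mathbb F$, the last group is dual to $H^2(\mathcal X^\Sigma,\Lambda(1))$. For $a$ in this group,
$$\big\langle\partial(\operatorname{cl}Z_v)_{v\in\Sigma},\,a\big\rangle=\pm\sum_{v\in\Sigma}\operatorname{inv}_v a(z_v).\tag{5.2}$$
Indeed, $\partial$ factors through $\bigoplus_v H^{2n}(V_{K_v},\Lambda(n))$, compatibly with cup products and direct image to $C$. On $C$, the trace of the boundary map is the sum of the local invariants.

For $v\notin\Sigma$ we have $a(z_v)=0$, because $a$ extends over $\mathcal X_{\mathcal O_v}$. So (5.2) vanishes by the hypothesis on $(z_v)$. Hence some class in $H^{2n}(\mathcal X,\Lambda(n))$ restricts to $\operatorname{cl}Z_v$ for all $v\in\Sigma$.

The sets of such classes are finite and nonempty. Taking the inverse limit over $\Sigma$ and $m$ gives $\alpha\in H^{2n}(\mathcal X,\mathbb Z_\ell(n))$ which restricts to $\operatorname{cl}Z_v$ at every place. By Theorem B, $\alpha$ is the class of some $Z\in CH_1(\mathcal X)\otimes\mathbb Z_\ell$. By (5.1), $Z$ restricts to $Z_v$ for every $v$. So the generic fibre of $Z$ maps to $(z_v)$.

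**Step 2: the general case.** Apply Gabber's theorem [IT, Theorem 2.4] to a projective model of $V$ over $C$. It gives a finite extension $K'/K$, a smooth projective $K'$-variety $V'$, and a generically finite surjection $h:V'\to V$ of degree prime to $\ell$. Moreover, $V'$ has a regular projective model whose reduced fibres have normal crossings. Further blow-ups in closed fibres make the crossings simple. Enlarging $K'$, we may take $V'$ geometrically connected. So Step 1 applies to $V'$.

Define $h^*$ on zero-cycles by extending scalars to $K'$ and pulling back along $V'\to V_{K'}$. Then $h_*h^*=\deg h$. By the projection formula, $h^*$ is adjoint to the transfer $H^2(V',\mu_{\ell^m})\to H^2(V,\mu_{\ell^m})$ under the Brauer–Manin pairing. So $(h^*z_v)$ is orthogonal to $\operatorname{Br}(V')\{\ell\}$, and it comes from a global class $z'$. The class $(\deg h)^{-1}h_*z'$ maps to $(z_v)$.

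If all the $z_v$ have degree one, we obtain a zero-cycle of degree prime to $\ell$ for each $\ell\ne p$. This gives the last assertion. ∎

## 6. Proof of Theorem D

We use Swinnerton-Dyer's idea of forcing rational points by making a Selmer group small, in the twisting framework of [MR] and [KMR]. We then combine these points into zero-cycles whose local classes depend only on the Selmer classes.

### 6.1. Reduction to one local symbol

Let $X=\prod E_i$. For a field $F\supset k$ and $I\subset\{1,\dots,r\}$, let $Z_I(F)\subset CH_0(\prod_{i\in I}E_{i,F})$ be generated by the multilinear symbols
$$\{P_i\}_{L/F}=N_{L/F}\Big(\prod_{i\in I}([P_i]-[0])\Big),\qquad L/F\text{ finite},\quad P_i\in E_i(L).$$
The commuting projectors that set one coordinate to $0$ give $CH_0(X_F)=\bigoplus_IZ_I(F)$. Saito's theorem for the curves $E_i$ handles the summands with $|I|\le1$.

Let $|I|\ge2$. At a place $v\nmid\ell\infty$ of good reduction, $Z_I(k_v)/\ell=0$. Indeed, $CH_0/\ell$ is unchanged by reduction [SS], and the Albanese kernel of an abelian variety over a finite field is zero [KS]. A map that is surjective modulo $\ell$ is surjective on completions. So it suffices to show that
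$$Z_I(k)\longrightarrow\prod_vZ_I(k_v)/\ell$$
is surjective. We may take $I=\{1,\dots,r\}$ with $r\ge2$.

Fix a place $v_0$ and a symbol $\{P_i\}_{L_0/k_{v_0}}$. We may assume that $P_i\notin\ell E_i(L_0)$ for all $i$. We shall construct a global class which, modulo $\ell$, is a unit multiple of this symbol at $v_0$ and is zero elsewhere.

By weak approximation and Krasner's lemma, choose a finite extension $K/k$ with a place $w\mid v_0$ such that $K_w=L_0$, and with a real place $w'\neq w$. Choose a quadratic extension $F/K$ which is complex at $w'$ and split at $w$, at all other archimedean places, and at all bad places. By making finitely many auxiliary primes split completely, we ensure that $F$ is linearly disjoint from $k(E_1[\ell],\dots,E_r[\ell])$.

Each $E_i/F$ has root number $-1$, since the places above a split place contribute in pairs. Finiteness of Tate–Shafarevich groups implies the parity conjecture [DD]. As $E_i(F)[\ell]=0$, the group $\operatorname{Sel}_\ell(E_i/F)$ has odd dimension.

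If $\ell=2$, replace $K$ by $F$ and $w$ by one place above it, and put $\mathcal M_i=\{E_i[2]\}$. If $\ell$ is odd, put $\mathcal M_i=\{E_i[\ell],E_i^F[\ell]\}$, where $E_i^F$ is the quadratic twist over $K$. Let $\Sigma$ be the set of places of $K$ that ramify in $F$, or lie above $v_0$, $\ell$, $\infty$ or a bad place of $X$. Write $G_\Sigma$ for the Galois group of the maximal extension of $K$ unramified outside $\Sigma$.

### 6.2. Selmer groups

Consider primes $q\notin\Sigma$ of $K$ that split completely in $F(\mu_\ell)$.

* Call $q$ *silent for $E_j$* if its Frobenius fixes no nonzero vector of $E_j[\ell]$. Then $H^1(K_q,E_j[\ell])=0$.
* Call $q$ *$i$-special* if it is silent for all $E_j$ with $j\ne i$, and its Frobenius is a nontrivial unipotent on $E_i[\ell]$.

Let $M\in\mathcal M_i$. The groups $H^1(K_v,M)$ carry quadratic forms which sum to zero on global classes, and the Kummer images are Lagrangian [PR], [KMR, §§3, 5]. At an $i$-special prime, $H^1(K_q,M)$ is a hyperbolic plane. Its two isotropic lines are the unramified line and one *ramified line*.

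For a finite set $Q$ of $i$-special primes, define $\operatorname{Sel}(M,Q)$ by the ramified lines at $Q$ and the Kummer images elsewhere. We need two facts.

**(a)** If localisation at a new $i$-special prime $q$ is nonzero on $\operatorname{Sel}(M,Q)$, then its kernel is $\operatorname{Sel}(M,Q\cup\{q\})$. Otherwise $\operatorname{Sel}(M,Q\cup\{q\})$ contains $\operatorname{Sel}(M,Q)$ with codimension one.

Indeed, by Poitou–Tate duality the Selmer group with no condition at $q$ maps onto an isotropic line of $H^1(K_q,M)$.

**(b)** For each $M\in\mathcal M_i$, let $H_M\subset H^1(K,M)$ be a finite subspace, and let $H'_M\subset H_M$ have codimension at most one. Then for infinitely many $i$-special $q$, the kernel of localisation on each $H_M$ is $H'_M$.

To see this, put $F_1=F(E_1[\ell],\dots,E_r[\ell])$. The group $\operatorname{Gal}(F_1/K)$ has a normal subgroup of order prime to $\ell$ with no invariants on $M$: take $\{\pm1\}$, or $A_3$ if $\ell=2$, in the $i$-th factor. So restriction to $F_1$ is injective on $H^1(K,M)$. The modules in $\mathcal M_i$ are absolutely irreducible and pairwise non-isomorphic. Hence evaluation
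$$\operatorname{Gal}(\overline K/F_1)\to\bigoplus_M\operatorname{Hom}(H_M,M)$$
is surjective. At an $i$-special prime with Frobenius $g$, localisation of an unramified class is evaluation at $g$ in the line $M/(g-1)M$. So (b) follows from Chebotarev's theorem.

**Lemma 6.1.** *For each $i$ there is a nonempty finite set $Q_i$ of $i$-special primes such that $\bigoplus_{M\in\mathcal M_i}\operatorname{Sel}(M,Q_i)$ is spanned by one class $\xi_i\in H^1(K,E_i[\ell])$. This class is the Kummer class of $P_i$ at $w$ and is zero at the other places of $\Sigma$. If $\ell=2$, then $|Q_i|$ is even.*

*Proof.* Pairing with the prescribed local classes defines a linear form on $H^1(G_\Sigma,E_i[\ell])$. By (b), its kernel is the kernel of localisation at some $i$-special $q$. Poitou–Tate duality then gives a class $\xi_i\neq0$ with the prescribed components, unramified outside $\Sigma\cup\{q\}$. It is isotropic at every place other than $q$, hence also at $q$. So $\xi_i\in\operatorname{Sel}(E_i[\ell],Q)$ for $Q=\emptyset$ or $Q=\{q\}$.

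Let $n_M$ be the dimension of $\operatorname{Sel}(M,Q)$, taken modulo $\xi_i$ when $M=E_i[\ell]$. By (a) and (b), we can add a prime to $Q$ so that $\xi_i$ stays in the Selmer group and each $n_M$ becomes $|n_M-1|$. For odd $\ell$, the two numbers $n_M$ have the same parity, because $\dim\operatorname{Sel}_\ell(E_i/F)$ is odd. So after a suitable positive number of steps all $n_M$ are zero.

For $\ell=2$, (a) gives $\dim\operatorname{Sel}(E_i[2],Q)\equiv1+|Q|\pmod 2$. So $|Q_i|$ is even. ∎

**Lemma 6.2.** *If $\ell$ is odd, there is a cyclic extension $L/F$ of degree $\ell$, dihedral over $K$, which is split above $\Sigma$ and ramified above every prime of $Q=\bigcup Q_i$. If $\ell=2$, there is for each $i$ a quadratic character $\psi_i$ which is trivial at $\Sigma$ and ramified at every prime of $Q=Q_i$. In both cases any other ramified prime is silent for all $E_j$.*

*Proof.* Let $\varepsilon$ be the character of $F/K$, which is trivial if $\ell=2$. We seek a class in $H^1(K,\mathbb F_\ell(\varepsilon))$. Prescribe zero at $\Sigma$ and ramified classes at $Q$. These define a linear form on $H^1(G_{\Sigma\cup Q},\mu_\ell(\varepsilon))$. By Kummer theory, this form is an element $\sigma\in\operatorname{Gal}(F_2/F(\mu_\ell))$, where $F_2$ is the elementary abelian $\ell$-extension cut out by that cohomology group. By Poitou–Tate duality and Chebotarev's theorem, it suffices to extend $\sigma$ to $F_1F_2$ so that it fixes no nonzero vector of any $E_j[\ell]$.

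For odd $\ell$, take an extension of $\ell$-power order. Multiply it by an involution that is trivial on $F_2$ and acts as $-1$ on every $E_j[\ell]$.

For $\ell=2$, the field $F_1\cap F_2$ is generated by the square roots of the discriminants $d_j$ of the $E_j$. The value of our linear form on $d_j$ is the parity of the number of primes of $Q_i$ inert in $F(\sqrt{d_j})$. This number is $|Q_i|$ for $j=i$ and $0$ otherwise, so it is even. Thus $\sigma$ is trivial on $F_1\cap F_2$, and it has an extension acting with order $3$ on every $E_j[2]$. ∎

### 6.3. Construction of the zero-cycle

We use the description of local conditions under twisting in [KMR, §5]. The Kummer image is unchanged at places where the character is trivial, and at good primes not dividing $\ell$ where it is unramified. For $E_i$, it becomes the ramified line at an $i$-special prime where the character ramifies.

**The case of odd $\ell$.** Let $\sigma$ generate $\operatorname{Gal}(L/F)$, and let $A_i$ be the kernel of the norm $\operatorname{Res}_{L/F}E_i\to E_i$. Then $A_i[1-\sigma]=E_i[\ell]$. By the two lemmas, the $(1-\sigma)$-Selmer group of $A_i/F$ is spanned by $\xi_i$.

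The Tate–Shafarevich group of $A_i$ is finite. Since $L/K$ is dihedral, its $(1-\sigma)$-torsion has even dimension [MR, Appendix A], and so is zero. Hence $\xi_i$ comes from a point $R_i\in E_i(L)$ of norm zero.

Let $v$ be a place of $F$ above $\Sigma$, and embed $L$ in $F_v$. Write $R_{i,j}\in E_i(F_v)$ for the image of $\sigma^jR_i$. To compute the Kummer class, solve $R_{i,j}=B_j-B_{j+1}$ with $\sum_j B_j=0$ over $\overline F_v$. This gives $\ell B_0=-\sum_{j=0}^{\ell-1} jR_{i,j}$, and therefore
$$\xi_{i,v}=-\sum_jjR_{i,j}\quad\text{in }E_i(F_v)/\ell .$$
Recall that $\sum_{j\in\mathbb F_\ell}j^m$ is $0$ for $0\le m<\ell-1$ and is $-1$ for $m=\ell-1$. Since $\sum_j R_{i,j}=0$, the function $j\mapsto R_{i,j}\bmod\ell$ is a polynomial of degree at most $\ell-2$. Its coefficient in degree $\ell-2$ is $\xi_{i,v}$.

Put
$$z=\{R_1,\ (1-\sigma)^{\ell-3}R_2,\ (1-\sigma)^{\ell-2}R_3,\ \dots,\ (1-\sigma)^{\ell-2}R_r\}_{L/F}.$$
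At $v$, the entries give polynomials in $j$ of degrees at most $\ell-2,1,0,\dots,0$. Their top coefficients are unit multiples of the $\xi_{i,v}$. The degrees add up to $\ell-1$, so summing over $j$ gives
$$z_v\equiv u\{\xi_{1,v},\dots,\xi_{r,v}\}\pmod\ell,$$
with a unit $u$ independent of $v$. There are two places of $F$ above $w$. So $N_{F/k}z$ is congruent to $2u\{P_i\}_{L_0/k_{v_0}}$ at $v_0$ and to zero elsewhere.

**The case $\ell=2$.** The $\psi_i$ are independent, as their ramification at the $Q_i$ shows. Let $L/F$ be the extension they define, and read indices modulo $r$.

The twists of $E_i$ by $\psi_i$ and by $\psi_i\psi_{i+1}$ both have $2$-Selmer group spanned by $\xi_i$. Their Tate–Shafarevich groups are finite, so have $2$-torsion of even dimension, hence zero. Thus $\xi_i$ comes from a point on each twist. We obtain $R_i,R'_i\in E_i(L)$ on which the Galois group acts by $\psi_i$ and $\psi_i\psi_{i+1}$ respectively.

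These points have the same Kummer class over $L$. So $R_i+R_i'=2T_i$ with $T_i\in E_i(L)$, and $T_i$ is unique because $E_i(L)[2]=0$. For $g\in\operatorname{Gal}(L/F)$ it follows that
$$gT_i=\begin{cases}\pm T_i&\text{if }\psi_{i+1}(g)=1,\\ \pm(T_i-R_i)&\text{if }\psi_{i+1}(g)=-1.\end{cases}$$

Put $z=\{T_1,\dots,T_r\}_{L/F}$. Every $v\in\Sigma$ splits completely in $L$. Summing over $g$ and using multilinearity gives
$$z_v\equiv\{2T_1-R_1,\dots,2T_r-R_r\}\equiv\{\xi_{1,v},\dots,\xi_{r,v}\}\pmod2 .$$
So $N_{F/k}z$ is congruent to $\{P_i\}_{L_0/k_{v_0}}$ at $v_0$ and to zero elsewhere. This proves Theorem D. ∎
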